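\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\s{\mathfrak{s}}
\def\ft{\mathfrak{t}}
\def\aff{\mathrm{aff}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\git}{/\!\!/}

\begin{document}
\title{Semisimple groups as maximal subgroups of Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

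\begin{abstract}
We prove that every non-trivial connected semisimple group $G$ is a maximal connected algebraic subgroup of $\Bir(\PP^n)$ for all $n>\dim G$. The main tool is a canonical ring attached to an anisotropic action of $G$, whose Iitaka fibration is fixed by every connected algebraic group containing $G$.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$, and varieties are irreducible. An \emph{algebraic subgroup} of $\Bir(X)$ is the image of an algebraic group acting rationally on the variety $X$. An \emph{overgroup} of a connected algebraic subgroup $G$ is a connected algebraic subgroup of $\Bir(X)$ containing it, and $G$ is \emph{maximal} if it has no other overgroup. We write $G_\aff$ for the largest connected linear subgroup of $G$. Semisimple groups are assumed to be connected.

The maximal subgroups are known for $\PP^2$ by Enriques \cite{Enr}, for $\PP^3$ by Umemura \cite{Ume} (see also \cite{BFT}), for all surfaces by Fong \cite{Fon}, and for the product of $\PP^2$ with an irrational curve by Fong and Zimmermann \cite{FZ}. Fong also found infinite increasing chains of connected algebraic subgroups on irrational ruled surfaces. For $n\geq4$, some connected algebraic subgroups of $\Bir(\PP^n)$ lie in no maximal one \cite{FFZ,Kol}.

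The modern proofs of maximality go through the equivariant birational maps between minimal surfaces or Mori fibre spaces, and these are hard to control in higher dimension. The known examples there include automorphism groups of flag varieties, and the orthogonal groups acting on the quadric fibrations of Floris and Zikas \cite{FlZ}. This leaves a basic problem.

\begin{question}
Which groups are maximal in higher dimension, and how can maximality be proved without listing birational models?
\end{question}

Our first result is that every semisimple group occurs, whatever its type and its centre.

\begin{theoremA}\label{A}
Let $G$ be a connected algebraic group such that $G_\aff$ is semisimple and non-trivial, and let $d\geq1$. Then $\Bir(G\times\PP^d)$ has maximal connected algebraic subgroups isomorphic to $G$. Their conjugacy classes depend on arbitrarily many parameters.
\end{theoremA}

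For groups with finite centre, this settles the first half of the question as soon as the dimension of the variety exceeds that of the group.

\begin{theoremA}\label{B}
Let $G$ be a connected algebraic group with finite centre and let $n>\dim G$. Then $G$ is isomorphic to a maximal connected algebraic subgroup of $\Bir(\PP^n)$ if and only if $G$ is semisimple and non-trivial.
\end{theoremA}

The bound on $n$ cannot be lowered in general, since $\SL_2$ is not in Umemura's list for $\PP^3$.

Both theorems rest on a general criterion. We call a variety $X$ with an action of a semisimple group $G$ \emph{anisotropic} if it has no equivariant rational map to $G/P$ for any parabolic subgroup $P\neq G$. In this case, the degenerations of the orbits put an orbifold structure on the field $K=\C(X)^G$. The pluricanonical forms of this orbifold define the \emph{Iitaka field} $I(X,G)\subset K$, and the action is \emph{of general type} if $I(X,G)=K$ (Definition \ref{canonical}). An action can be of general type even though both $X$ and its quotient are rational.

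\begin{theoremA}\label{C}
Let $X$ be a variety of any dimension and let $G\subset\Bir(X)$ be semisimple.
\begin{enumerate}
\item If $G$ is maximal and its general stabilizers are reductive, then $X$ is anisotropic.
\item If $X$ is anisotropic, then every overgroup of $G$ acts trivially on $I(X,G)$.
\item If $X$ is anisotropic and the action is of general type, then every overgroup of $G$ is semisimple and has the same field of invariants as $G$. In particular, $G$ lies in a maximal connected algebraic subgroup.
\end{enumerate}
\end{theoremA}

For $G$ trivial, (2) is the classical fact that connected groups act trivially on the base of the Iitaka fibration. In general an overgroup does not normalize $G$, so it has no reason to act on $K$ at all. We use invariant theory to turn its vector fields into a relative pluri-anticanonical section on the quotient orbifold. Anisotropy ensures that this section is not zero.

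The criterion also applies to free actions, where the orbifold structure is arithmetic. If $D$ is a central division algebra of degree $\ell$ over a function field, let $X_D$ be a model over $\C$ of the corresponding $\PGL_\ell$-torsor. The ramification of $D$ defines a Kodaira dimension, as in the work of Chan and Ingalls \cite{CI} (see \S\ref{division}).

\begin{theoremA}\label{D}
If $D$ has prime degree $\ell$ and is of general type, then $\PGL_\ell$ is a maximal connected algebraic subgroup of $\Bir(X_D)$.
\end{theoremA}

Several ideas come from earlier work. Our multiplicities are modelled on those of \cite{CI} and on Campana's orbifold base \cite{Cam}. The principle that anisotropy forces orbits to be closed is taken from Kempf \cite{Kem}. The examples in Theorem \ref{A} are inspired by Umemura's quadric fibrations, with the hyperelliptic curve replaced by a cameral cover in the sense of Donagi \cite{Don}.

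\section{Preliminaries}

\subsection{Models and invariants}\label{models}

We use the following standard facts about a connected algebraic subgroup $G\subset\Bir(X)$.

By Weil's regularization theorem, equivariant completion \cite{Bri} and equivariant resolution, $G$ acts regularly on a smooth projective model of $X$.

By Rosenlicht's theorem, a dense $G$-stable open subset has a geometric quotient, with function field $K=\C(X)^G$. The generic fibre $O$ of this quotient is a homogeneous space over $K$, possibly without a $K$-point. We call it the \emph{generic orbit}. Every equivariant rational map from $X$ is defined on $O$.

Stabilizers of points are affine \cite{BSU}. Hence $\dim (G\cdot x)=\dim(G/G_\aff)+\dim (G_\aff\cdot x)$ for all $x$. A torus acting faithfully acts generically freely, so the rank of $G_\aff$ is at most the dimension of a general orbit.

\begin{lemma}\label{reductive}
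If $G\subset\Bir(X)$ is maximal and has no dense orbit, then $G_\aff$ is reductive.
\end{lemma}

\begin{proof}
Otherwise the centre $V$ of the unipotent radical of $G_\aff$ is a non-zero vector group, normal in $G$. Choose a non-constant $h\in\C(X)^G$. The formula
\[
(v_0,\dots,v_N)\cdot x=\Big(\sum h(x)^iv_i\Big)\cdot x
\]
extends the action of $G$ to a rational action of $V^{N+1}\rtimes G$. If $\xi\neq0$ is a vector field coming from $V$, the fields $h^i\xi$ are linearly independent. So $G$ has overgroups of arbitrarily large dimension.
\end{proof}

\subsection{Anisotropic actions}

In the rest of this section, $G$ is semisimple and $X$ is an anisotropic $G$-variety. The action need not be faithful.

\begin{lemma}\label{closed}
Let $V$ be a $G$-module and let $f\colon X\dashrightarrow\PP(V)$ be an equivariant rational map, represented by $v\in V\otimes\C(X)$. Then the geometric orbit of $v$ is closed. The same holds for the vectors on the line $f(x)$, for general $x\in X$.
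\end{lemma}

\begin{proof}
Let $\delta$ be the dimension of the orbit of $v$, and let $\Sigma\subset V$ be the closed cone of vectors whose orbit has dimension less than $\delta$. Suppose that the orbit of $v$ is not closed. Then its closure meets $\Sigma$.

In this situation, Kempf \cite[Theorems 3.4 and 4.2]{Kem} attaches to $v$ a canonical parabolic subgroup $P_v$, defined over $\C(X)$. It is the parabolic subgroup of a non-trivial cocharacter, so it is proper. Being canonical, it is unchanged when $v$ is multiplied by a scalar, it satisfies $P_{gv}=gP_vg^{-1}$, and it is compatible with the $\C$-automorphisms of $\C(X)$. It therefore defines an equivariant rational map from $X$ to some $G/P$ with $P\neq G$, a contradiction.

So the orbit of $v$ is closed and disjoint from $\Sigma$. Some invariant polynomial then vanishes on $\Sigma$ but not at $v$, and this gives the last assertion.
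\end{proof}

Suppose that $X$ is smooth and projective, and embed it equivariantly in some $\PP(V)$. By Lemma \ref{closed}, a general point is semistable and its orbit is closed in $X^{ss}$. Hence the general fibre of
\[
\pi\colon X^{ss}\to Y=X^{ss}\git G
\]
is a single orbit, and $Y$ is a normal projective model of $K=\C(X)^G$.

We recall Luna's slice theorem \cite{Lun}. If the orbit of $x$ is closed in $X^{ss}$, then its stabilizer $R$ is reductive, and \'etale locally on $Y$ the map $\pi$ is isomorphic to $G\times^RN_x\to N_x\git R$, where $N_x=T_xX/T_x(G\cdot x)$. The conjugacy class of $R$ defines a finite stratification of $Y$, and the stratum through $\pi(x)$ has dimension $\dim N_x^R$.

In particular, the general stabilizers are conjugate to a single reductive subgroup $H$, and $\pi$ is a $G/H$-bundle over the open stratum $Y^\circ$. The fixed points of $H$ in this bundle form a torsor under $N_G(H)/H$. Its generic fibre
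\[
\cP=O^H
\]
is a torsor over $K$ which does not depend on the model.

\subsection{The canonical ring of an action}

\begin{definition}\label{canonical}
Let $\nu$ be a divisorial valuation of $K$. Its \emph{multiplicity} $m(\nu)$ is the least $e$ such that $\cP$ extends to a torsor over the ring of integers of some totally ramified extension of degree $e$ of the completion $K_\nu$. If there is no such $e$, we put $m(\nu)=\infty$.

Let $\mathcal R_j$ be the space of rational $j$-canonical forms $\omega$ of $K$ such that
\[
\nu(\omega)\geq-j\Big(1-\frac1{m(\nu)}\Big)\quad\text{for every divisorial valuation }\nu.
\]
The ring $\bigoplus_j\mathcal R_j$ is the \emph{canonical ring} of the action. The \emph{Iitaka field} $I(X,G)$ is the algebraic closure in $K$ of the field generated over $\C$ by the ratios of non-zero elements of the same degree.
\end{definition}

The extensions in this definition do not change the residue field. This is why $m(\nu)$ can detect the ramification of a Brauer class.

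\begin{example}\label{umemura}
Let $g(t)$ be a square-free polynomial of degree $2s>0$, and let $\mathrm{SO}_3$ act on the rational threefold $x^2+y^2+z^2=g(t)$. This is Umemura's quadric fibration. Here $H$ is a maximal torus and $\cP$ is the double cover $u^2=g(t)$. The multiplicity is $2$ at the roots of $g$ and $1$ elsewhere. The action is of general type exactly when $s\geq3$.
\end{example}

The next lemma bounds the multiplicities on any model $\pi\colon X^{ss}\to Y$ as above.

\begin{lemma}\label{mult}
Let $E\subset Y$ be a prime divisor, $y\in E$ a general point and $t$ a local equation of $E$ at $y$. Let $x$ lie in the closed orbit of $\pi^{-1}(y)$, and let $e$ be the order of vanishing of $t\circ\pi$ at $x$. Then $m(\nu_E)\leq e$.
\end{lemma}

\begin{proof}
If $E$ meets $Y^\circ$, then $m(\nu_E)=1$. Otherwise the stratum through $y$ coincides with $E$ near $y$. Write $N_x=N_x^R\oplus V$ as an $R$-module. Then $\dim N_x^R=\dim Y-1$, so $\C[V]^R$ is a normal graded ring of dimension one. It is thus a polynomial ring $\C[t_0]$, with $t_0$ homogeneous.

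In Luna's local model, $t$ and $t_0$ define the same reduced divisor of the quotient, so they differ by a unit. Hence $\deg t_0=e$. Moreover, for general $c$ the set $\{t_0=c\}\subset V$ is a single $R$-orbit whose stabilizers are conjugate to $H$ in $G$. By homogeneity, this holds for every $c\neq0$.

Let $U$ be a small affine neighbourhood of $y$ with $U\setminus E\subset Y^\circ$. Let $Z\subset\pi^{-1}(U)$ be the union of the closed orbits over $E\cap U$. By the local model, $Z$ is closed, it is smooth over $E\cap U$, and its normal space at $x$ is $V$. If $J$ is its ideal, then $t\in J^e$.

Consider the deformation to the normal cone $\Spec\bigoplus_{j\in\mathbb Z}J^js^{-j}$, where $J^j$ is the unit ideal for $j\leq 0$. Let $\mathcal X$ be the hypersurface $ts^{-e}=1$ in it. There is a $G$-invariant morphism
\[
\mathcal X\to U'=\{s^e=t\}\subset U\times\mathbb A^1 .
\]
Over $s\neq0$, it is the pull-back of $\pi$. The locus $s=0$ in $\mathcal X$ is the subset of the normal bundle of $Z$ where the initial form of $t$ equals $1$. This locus is smooth over $E\cap U$, with fibres $G\times^R\{t_0=c\}\simeq G/H$.

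Therefore $\mathcal X\to U'$ is smooth and all its fibres are isomorphic to $G/H$. As $H$ is reductive, $\mathcal X^H\to U'$ is smooth, and so it is a torsor under $N_G(H)/H$ extending $\cP$. Finally, $U'\to U$ is totally ramified of degree $e$ along $E$.
\end{proof}

\section{Maximality}

\subsection{Overgroups and the Iitaka field}

\begin{proof}[\bf Proof of Theorem \ref{C} (1)]
Assume that the general stabilizers are reductive and that there is an equivariant map $O\to(G/P)_K$, where $P=L\ltimes U$ is a proper parabolic subgroup. We show that $G$ is not maximal.

Let $O_P$ be the fibre over the base point. It is homogeneous under $P$, and its stabilizers meet $U$ trivially because they are reductive. So $O_P\to O_L=O_P/U$ is an $L$-equivariant $U$-torsor. The base is homogeneous under $L$ with reductive stabilizers, hence affine.

This torsor has an $L$-equivariant section. Indeed, by filtering $U$ we reduce to a torsor under an $L$-module. Its sections form a non-empty affine space on which the reductive group $L$ acts rationally, so one of them is fixed.

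It follows that $O\simeq G\times^LO_L$. This is an open subset of $(G\times^PO_L)\times G/P^-$, where $P$ acts on $O_L$ through $L$ and $P^-$ is opposite to $P$. Hence $G\times G$ acts rationally on $X$, extending the diagonal action of $G$. A simple factor of $G$ not contained in $P$ acts non-trivially on both factors of the product. So the image of $G\times G$ is larger than $G$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{C} (2)]
Let $G'$ be an overgroup, with Lie algebra $\g'$. Put $K'=\C(X)^{G'}$. Since $G'$ is connected, $K'$ is algebraically closed in $\C(X)$. We may assume that $X$ is smooth and projective, that $G'$ acts regularly, and that the map from $X$ to a projective model $Y'$ of $K'$ is a morphism. Let $\pi\colon X^{ss}\to Y$ be the quotient by $G$, as above. The map $X^{ss}\to Y'$ factors through a morphism $Y\to Y'$. Let $c$ be its relative dimension. If $c=0$, then $K'=K$ and there is nothing to prove.

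\emph{Step 1: a relative anticanonical section.} Let $\theta\in\Omega^c_{K/K'}$ be non-zero. The vector fields in $\g'$ are regular on $X$ and tangent to the fibres of $X\to Y'$. Contracting them with $\pi^*\theta$ gives a $G$-equivariant rational map
\[
\Phi_\theta\colon X\dashrightarrow(\textstyle\bigwedge^c\g')^* .
\]
This map is not zero, because at a general point $\g'$ spans the tangent space to the fibre of $X\to Y'$. By Lemma \ref{closed}, its general value is a non-zero vector with closed $G$-orbit. So there is a $G$-invariant homogeneous polynomial $f$, of degree $a>0$, such that
\[
q(\theta)=f\circ\Phi_\theta
\]
is a non-zero element of $K$. We fix this $f$. Then $q(u\theta)=u^aq(\theta)$ for all $u\in K^*$.

\emph{Step 2: its orders of vanishing.} Let $E\subset Y$ be a prime divisor dominating $Y'$, and take $y,t,x,e$ as in Lemma \ref{mult}. Both $Y$ and $E$ are smooth over $Y'$ at $y$. So $\Omega^c_{Y/Y'}$ has a local generator $\theta=dt\wedge dy_2\wedge\dots\wedge dy_c$, with the $y_i$ regular at $y$.

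Each coordinate of $\Phi_\theta$ is a determinant whose entries are regular at $x$, and whose first row has the form $(\xi_1(t),\dots,\xi_c(t))$ with $\xi_i\in\g'$. It therefore vanishes at $x$ to order at least $e-1$, and $q(\theta)$ vanishes there to order at least $a(e-1)$. On the other hand, since $y$ is general, $q(\theta)$ is a unit times a power of $t$ near $y$. So its order at $x$ is $e\,\nu_E(q(\theta))$. With Lemma \ref{mult}, we obtain
\begin{equation}\label{order}
\nu_E(q(\theta))\geq a\Big(1-\frac1e\Big)\geq a\Big(1-\frac1{m(\nu_E)}\Big).
\end{equation}

\emph{Step 3: pairing with the canonical ring.} Fix a non-zero rational form $\eta$ of top degree on $Y'$. For $\omega\in\mathcal R_{aj}$, write $\omega=h\,(\theta\wedge\eta)^{\otimes aj}$ with $h\in K$, and put
\[
\psi(\omega)=h\,q(\theta)^j\in K .
\]
This function does not depend on $\theta$. For $E$ and $\theta$ as in Step 2, we have $\nu_E(h)=\nu_E(\omega)$. By \eqref{order} and Definition \ref{canonical}, $\psi(\omega)$ has no pole along $E$.

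Thus $\psi(\omega)$ is regular on the generic fibre of $Y\to Y'$, which is normal and projective, and so it lies in $K'$. If $\omega_1,\omega_2\in\mathcal R_j$ are non-zero, then
\[
(\omega_1/\omega_2)^a=\psi(\omega_1^a)/\psi(\omega_2^a)\in K'.
\]
Hence $I(X,G)\subset K'$.
\end{proof}

\subsection{Overgroups with the same invariants}

In this subsection, $G\subset\Bir(X)$ is semisimple and $X$ is anisotropic. We call an overgroup \emph{vertical} if its field of invariants is $K=\C(X)^G$.

\begin{lemma}\label{notorus}
A rational action of $\Gm$ on $X$ which commutes with $G$ and fixes $K$ is trivial.
\end{lemma}

\begin{proof}
Such an action is regular on the generic orbit $O$, which is affine. If it is non-trivial, then $K[O]$ contains a non-zero finite-dimensional complex $G$-module on which $\Gm$ acts by a non-trivial character. This gives a non-zero equivariant rational map $f$ from $X$ to a $G$-module, with $f(\lambda\cdot x)=\lambda^wf(x)$ for some $w\neq0$. For general $x$ we have $\lambda\cdot x\in G\cdot x$, so the orbit of $f(x)$ is stable under scalars. It is therefore not closed, which contradicts Lemma \ref{closed}.
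\end{proof}

\begin{proposition}\label{semisimple}
Every vertical overgroup $G'$ is semisimple, of rank at most $\dim G$.
\end{proposition}

\begin{proof}
The general orbits of $G\subset G'_\aff\subset G'$ have the same dimension. By \S\ref{models}, $G'$ is linear and has rank at most $\dim G$.

Suppose that $G'$ is not reductive, and let $V$ be the centre of its unipotent radical. Let $X\dashrightarrow X_1$ be the rational quotient by $V$. The $G$-variety $X_1$ is anisotropic, so the stabilizer $H_1\subset G$ of a general point is reductive. The $V$-orbit lying over this point is an affine space of positive dimension, on which $H_1$ acts by affine maps. Hence $H_1$ has a fixed point in it. Since $G'$ is vertical, $H_1$ also has a dense orbit there, so the fixed point is unique. The homotheties centred at these fixed points define a non-trivial rational action of $\Gm$, which commutes with $G$ and fixes $\C(X_1)\supset K$. This contradicts Lemma \ref{notorus}.

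So $G'$ is reductive, and by the same lemma its centre is finite.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{C} (3)]
By (2), every overgroup is vertical. By Proposition \ref{semisimple}, the overgroups are semisimple of bounded dimension. One of largest dimension is maximal.
\end{proof}

\begin{lemma}\label{dichotomy}
Let $G'$ be a vertical overgroup, and let $O\subset O'$ be the generic orbits of $G$ and $G'$. One of the following holds.
\begin{enumerate}
\item The stabilizers of $G'$ on $O'$ are reductive, and $O=O'$.
\item There is a $G'$-equivariant morphism $O'\to(G'/P_0)_K$, where $P_0\neq G'$ is parabolic. The group $G$ has a dense orbit $G/M_0$ in $G'/P_0$, and $O$ maps onto $(G/M_0)_K$ with geometrically irreducible fibres.
\end{enumerate}
\end{lemma}

\begin{proof}
If the stabilizers are reductive, then $O'$ is affine, so it is closed in $V\otimes K$ for some $G'$-module $V$. By Lemma \ref{closed}, the open subset $O\subset O'$ is also closed.

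Otherwise we use the theorem of Borel and Tits \cite{BT}: the normalizer of a non-trivial unipotent subgroup lies in a proper parabolic subgroup canonically attached to it. Applied to the unipotent radicals of the stabilizers, this gives an equivariant morphism $O'\to G'/P_0$ over $\overline K$. It is canonical, hence defined over $K$. Its fibres are homogeneous under parabolic subgroups, so they are irreducible. The remaining assertions follow because $O$ is dense and open in $O'$.
\end{proof}

\subsection{Proof of Theorems \ref{A} and \ref{B}}

Let $S$ be a non-trivial semisimple group, with maximal torus $T$ and Weyl group $W$. Let $b$ be the largest dimension of a semisimple group of rank at most $\dim S$. The weights of $T$ in the $S$-modules of dimension at most $b$ form a finite set, which contains $0$ and the roots. By Dirichlet's theorem, we can fix a prime $p$ such that:
\begin{itemize}
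\item $p\equiv1\pmod{|W|}$, and $p$ does not divide the order of the centre of $S$;
\item these weights have pairwise distinct restrictions to the $p$-torsion subgroup $T[p]$.
\end{itemize}
For any field $K\supset\C$ and any maximal torus $T_K\subset S_K$, the second condition gives:
\begin{equation}\label{stable}
\text{in an $S_{\overline K}$-module of dimension at most $b$, every $T_K[p]$-stable subspace is $T_K$-stable.}
\end{equation}
Here $T_K$ need not be split. We call it \emph{full} if the Galois group of $K$ acts on its character group through the whole Weyl group.

\begin{proposition}\label{rigid}
Let $X$ be an $S$-variety with field of invariants $K$ and generic orbit $O=S_K/T_K[p]$, where $T_K$ is full. Then:
\begin{enumerate}
\item the action is faithful and anisotropic;
\item $m(\nu)$ is at least the ramification index of $\nu$ in the splitting field of $T_K$;
\item $S$ has no vertical overgroup other than itself.
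\end{enumerate}
\end{proposition}

\begin{proof}
(1) The kernel is a finite normal $p$-subgroup of $S$, hence trivial. An equivariant map $O\to(S/P)_K$ gives a parabolic $K$-subgroup containing $T_K[p]$. By \eqref{stable}, it is normalized by $T_K$, so it contains $T_K$. Its set of roots is then stable under the Weyl group, and $P=S$.

(2) The identity component of the centralizer of $T[p]$ is $T$. So $\cP$ consists of the cosets $gT_K[p]$ with $g^{-1}Tg=T_K$, and it is a torsor under $N_S(T)/T[p]$. The $W$-torsor $T\backslash\cP$ parametrizes the Borel subgroups containing $T_K$, so it is the spectrum of the splitting field. It is unramified over any ring of integers over which $\cP$ extends.

(3) Let $S'$ be a vertical overgroup. By Proposition \ref{semisimple}, it is semisimple, and \eqref{stable} applies to its Lie algebra $\s'$. Let $H'\subset S'_K$ be the stabilizer of the base point of $O$, so that $H'\cap S_K=T_K[p]$. We treat the two cases of Lemma \ref{dichotomy}.

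\emph{Case (2) does not occur.} Let $P'\subset S'_K$ be the stabilizer of the image of the base point in $S'/P_0$, and let $M=P'\cap S_K$. By \eqref{stable}, $T_K$ normalizes $P'$, so $T_K\subset M$. The fibre $M/T_K[p]$ is irreducible, so $M$ is connected.

The image of the base point is a $K$-point of $S/M_0$, and we write it as $gM_0$ with $g\in S(\overline K)$. Then $g^{-1}Mg=M_0$, and $g^{-1}\sigma(g)\in M_0(\overline K)$ for every $\sigma$ in the Galois group. After multiplying $g$ by an element of $M_0(\overline K)$, we may assume that $T_0=g^{-1}T_Kg$ is a maximal torus of $M_0$ defined over $\C$. The elements $g^{-1}\sigma(g)$ then normalize $T_0$, and they induce the Galois action on the characters of $T_K$. Since $T_K$ is full, $M_0$ contains $N_S(T_0)$.

The set of roots of the connected group $M_0$ is therefore stable under the Weyl group, hence symmetric, and $M_0$ is reductive. Its Weyl group contains every reflection of $W$, so every root of $S$ is a root of $M_0$. Thus $M_0=S$. This is impossible, because $S/M_0$ is dense in $S'/P_0$.

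\emph{In case (1), we have $S'=S$.} We work over $\overline K$ and write $T$ for $T_K$. Since $S$ is transitive on $S'/H'$, it is transitive on the connected finite cover $S'/H'^\circ$. This cover is then a quotient of $S$ by a finite group, so its Picard group is finite. The character group of $H'^\circ$ embeds in this Picard group, so the reductive group $H'^\circ$ is semisimple.

By \eqref{stable}, $T$ normalizes $H'^\circ$. So $R=T\cdot H'^\circ$ is a connected reductive group, with Lie algebra $\mathfrak r=\ft\oplus\h'$. From $\s'=\s\oplus\h'$ we get
\[
\s'/\mathfrak r=\s/\ft=\bigoplus_{\alpha>0}\Pi_\alpha,\qquad \Pi_\alpha=\s_\alpha\oplus\s_{-\alpha}.
\]
Let $\mathfrak m$ be the orthogonal complement of $\mathfrak r$ for the Killing form of $\s'$, and let $\varpi\colon\s'\to\ft$ be the projection with kernel $\h'\oplus\mathfrak m$. It is $R$-invariant, so it kills the root spaces $\s_\alpha$. For $\chi\in\ft^*$, the formula
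\[
\beta_\chi(u,v)=\chi(\varpi[u,v])
\]
defines an $R$-invariant alternating form on $\s'/\mathfrak r$. The planes $\Pi_\alpha$ are mutually orthogonal, and on $\Pi_\alpha$ this form is $\chi(\alpha^\vee)$ times a fixed area form.

Take $\chi$ and $\chi'$ general. Then $\beta_\chi$ is non-degenerate, and $\beta_\chi^{-1}\beta_{\chi'}$ acts on $\Pi_\alpha$ by the scalar $\chi'(\alpha^\vee)/\chi(\alpha^\vee)$. These scalars are pairwise distinct, so $R$ preserves each $\Pi_\alpha$.

The linear form $\chi\circ\varpi$ is Killing dual to an element $z$ of the centre of $\mathfrak r$. Since $\beta_\chi$ is non-degenerate, $z$ acts invertibly on $\s'/\mathfrak r$. Its trace on $\Pi_\alpha$ is zero, so it has two distinct eigenlines there, and $R$ preserves both. The semisimple group $H'^\circ$ therefore acts trivially on $\s'/\mathfrak r$, and hence on $\s'/\h'$.

A reductive group which fixes a point and its tangent space acts trivially. So $H'^\circ$ lies in the kernel of the action of $S'_{\overline K}$ on $O'_{\overline K}$. This kernel is a normal subgroup of a semisimple group, so it is defined over $\C$. It then acts trivially on $X$, and is trivial. Thus $H'$ is finite and $\dim S'=\dim S$.
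\end{proof}

We now construct full tori with highly ramified splitting fields. Let $r$ be the rank of $S$, and let $F_1,\dots,F_r$ be homogeneous generators of $\C[\ft]^W$, of degrees $d_1,\dots,d_r$. Fix $d\geq1$ and $k\geq d+2$, and put
\[
A_k=\bigoplus_iH^0(\PP^d,\cO(kd_i)).
\]
For $a\in A_k$, let $Z_a$ be the subscheme of the total space of $\ft\otimes\cO(k)$ defined by the equations $F_i=a_i$. The projection $\rho\colon Z_a\to\PP^d$ is the quotient by $W$.

\begin{lemma}\label{cameral}
For $a$ in a dense open subset $A_k^\circ\subset A_k$, the following hold.
\begin{enumerate}
\item The scheme $Z_a$ is a smooth projective variety with ample canonical bundle.
\item There is a full maximal torus of $S$ over $\C(\PP^d)$ with splitting field $\C(Z_a)$.
\item The $a'\in A_k^\circ$ for which there is a birational map $Z_a\dashrightarrow Z_{a'}$ conjugating $W$ to $W$ lie in a constructible set of dimension at most $(d+1)^2+r^2$.
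\end{enumerate}
\end{lemma}

\begin{proof}
(1) The total space of the family $(Z_a)$ is an affine bundle over $\ft\otimes\cO(k)$, so a general $Z_a$ is smooth. The ring $\C[\ft]$ is free over $\C[\ft]^W$. Hence
\[
\rho_*\cO_{Z_a}=\bigoplus_jC_j\otimes\cO(-jk),
\]
where $\bigoplus C_j$ is the coinvariant algebra, with $C_0=\C$ and $C_1=\ft^*$. In particular, $Z_a$ is connected. By adjunction, its canonical bundle is $\rho^*\cO\big(k\sum(d_i-1)-d-1\big)$, which is ample.

(2) For general $a$, the map $\rho$ is generically \'etale. Trivializing $\cO(k)$ at the generic point, we view $a$ as a $\C(\PP^d)$-point of $\ft/W$ outside the discriminant. Kostant's section \cite{Kos} of $\s\to\ft/W$ lifts it to a regular semisimple element, whose centralizer is a maximal torus. The Borel subgroups containing this torus correspond to the points of $\ft$ above $a$, that is, to the geometric generic fibre of $\rho$. As $Z_a$ is irreducible, the torus is full and its splitting field is $\C(Z_a)$.

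(3) By (1), such a birational map is an isomorphism. It induces an automorphism of $\PP^d$, so it respects $\rho^*\cO(k)$. We have
\[
H^0(Z_a,\rho^*\cO(k))=H^0(\PP^d,\cO(k))\oplus\ft^*,
\]
and $\ft^*$ is the sum of the non-trivial isotypic components, so it is respected too. Thus $Z_{a'}$ is the image of $Z_a$ under an element of $\mathrm{GL}_{d+1}\times\mathrm{GL}(\ft)$. The subvariety $Z_{a'}$ determines $a'$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{A}]
Put $S=G_\aff$, $B=G/S$ and $K=\C(\PP^d)$. Take $a\in A_k^\circ$, and let $T_K\subset S_K$ be the torus of Lemma \ref{cameral}. Let $X_a$ be a model over $\C$ of the homogeneous space $G_K/T_K[p]$. The kernel of the action of $G$ is a central $p$-subgroup of $S$, so the action is faithful.

\emph{The variety $X_a$ is birational to $G\times\PP^d$.} Let $Q=G_K/T_K$. Then $G_K\to Q$ is a $T_K$-torsor, and $G_K/T_K[p]\to Q$ is its push-forward by the $p$-th power map of $T_K$. The group $H^1(K(Q),T_K)$ is killed by $|W|$, because $T_K$ splits over an extension of that degree. Since $p\equiv1\pmod{|W|}$, the two torsors have isomorphic generic fibres. Hence $G_K/T_K[p]$ is birational to $G_K$ over $K$.

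\emph{The action of $S$.} Its field of invariants is $K_1=\C(\PP^d\times B)$. By Rosenlicht's decomposition \cite{BSU}, we have $G=S\cdot Z(G)$. So $T\cdot Z(G)\to B$ is a torsor under the split torus $T$, and it has a rational section $\tau$. The generic $S$-orbit therefore has a $K_1$-point, with stabilizer the $p$-torsion of the torus $\tau T_K\tau^{-1}$. This torus is full over $K_1$, with splitting field $\C(Z_a\times B)$. So Proposition \ref{rigid} applies.

Let $\omega$ be a $W$-invariant regular $j$-canonical form on $Z_a\times B$, viewed as a form of $K_1$. Let $\nu$ be a divisorial valuation of $K_1$, and let $w$ lie above it with ramification index $\varepsilon$. Then
\[
0\leq w(\omega)=\varepsilon\,\nu(\omega)+j(\varepsilon-1).
\]
Since $\varepsilon\leq m(\nu)$, we get $\omega\in\mathcal R_j$. The canonical bundle of $Z_a$ is ample and that of the abelian variety $B$ is trivial. So the ratios of such forms generate $K$, and $K\subset I(X_a,S)$.

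\emph{The group $G$ is maximal.} Let $G'$ be an overgroup of $G$. By Theorem \ref{C} (2), it acts trivially on $K$. The orbits of $G'_\aff$ are unirational, so they are contracted by the map to $B$. Hence $G'_\aff$ is a vertical overgroup of $S$, and $G'_\aff=S$ by Proposition \ref{rigid} (3). By \S\ref{models}, the general orbits of $G'$ then have dimension $\dim G'$. They lie in the fibres over $\PP^d$, which have dimension $\dim G$. So $G'=G$.

\emph{Conjugacy classes.} The subgroup $G\subset\Bir(X_a)$ determines the fields $K\subset K_1$ and the torsor $\cP$ of the action of $S$. It thus determines the extension $\C(Z_a\times B)$ of $K_1$, and $\C(Z_a)$ is the algebraic closure of $K$ in it. By Lemma \ref{cameral} (3), each conjugacy class meets $A_k^\circ$ in a set of dimension at most $(d+1)^2+r^2$. On the other hand, $\dim A_k$ tends to infinity with $k$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{B}]
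If $G$ is semisimple and non-trivial, it is a rational variety, and we apply Theorem \ref{A} with $d=n-\dim G$. Conversely, let $G\subset\Bir(\PP^n)$ be maximal, with finite centre and $\dim G<n$. It is non-trivial, and it is linear because its centre is finite. It has no dense orbit, so it is reductive by Lemma \ref{reductive}, and hence semisimple.
\end{proof}

\subsection{Proof of Theorem \ref{D}}\label{division}

Let $D$ be a central division algebra over a function field $K$. For a divisorial valuation $\nu$, let $r_D(\nu)$ be the order of the residue of $D$ in $H^1(\C(\nu),\mathbb Q/\mathbb Z)$. We say that $D$ is \emph{of general type} if Definition \ref{canonical}, with $r_D$ in place of $m$, gives the Iitaka field $K$.

For example, a quaternion algebra over $\C(\PP^2)$ ramified exactly along a smooth curve of degree at least $7$ is of general type. In that case $X_D$ is a rationally connected fivefold.

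\begin{proof}[\bf Proof of Theorem \ref{D}]
Put $G=\PGL_\ell$. Here $H$ is trivial and $\cP=O$ is the torsor of $D$. Since $D$ is a division algebra, this torsor has no reduction to a proper parabolic subgroup, so $X_D$ is anisotropic. A totally ramified extension of degree $e$ multiplies the residue by $e$. Hence $m(\nu)\geq r_D(\nu)$, and the action is of general type. By Theorem \ref{C}, any overgroup $G'$ is vertical and semisimple. We apply Lemma \ref{dichotomy}.

In case (2), the torsor reduces to a subgroup $M_0\neq G$. This subgroup is connected, because it is isomorphic to a geometric fibre of $O\to(G/M_0)_K$. It lies in no proper parabolic subgroup. So the identity component $\widetilde M$ of its preimage in $\SL_\ell$ is irreducible on $\C^\ell$, and hence semisimple. If $\widetilde M$ did not contain $\mu_\ell$, the torsor would lift to $\SL_\ell$ and $D$ would be split. Thus $\widetilde M$ has rank at most $\ell-1$, and the prime $\ell$ divides the order of its centre. By the classification of semisimple groups, $\widetilde M=\SL_\ell$. This contradicts $M_0\neq G$.

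In case (1), $G'$ acts transitively on a general $G$-orbit, with reductive stabilizers. This action is faithful, since $G'$ has only finitely many normal algebraic subgroups. Choose maximal compact subgroups $G_c\subset G'_c$ of $G\subset G'$. Choose a point of the orbit whose stabilizer meets $G'_c$ in a maximal compact subgroup. Its $G'_c$-orbit is a Zariski dense compact connected manifold of real dimension $\dim G$. The group $G_c$ acts freely on this manifold, and hence transitively. So $G'_c$ is a group of isometries of a left-invariant metric on $G_c$.

By a theorem of Ochiai and Takahashi \cite{OT}, the identity component of the isometry group of such a metric on a compact simple group consists of products of left and right translations. Therefore $G_c$ is normal in $G'_c$, and $G$ is normal in $G'$. If $G'\neq G$, then $G'$ contains a copy of $\Gm$ commuting with $G$, which contradicts Lemma \ref{notorus}.
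\end{proof}

\begin{remark}
These results do not amount to a classification of the maximal subgroups in every dimension.
\begin{enumerate}
\item By Lemma \ref{reductive} and Theorem \ref{B}, the only groups of dimension less than $n$ left undecided in $\Bir(\PP^n)$ are the reductive groups with infinite centre.
\item General type is not necessary for maximality. The group in Example \ref{umemura} is already maximal for $s=2$, by \cite{Ume,BFT}.
\item The proofs use characteristic zero, through Luna's theorem, generic smoothness and equivariant resolution.
\end{enumerate}
\end{remark}

\end{document}
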